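\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bx}{\operatorname{box}}
\newcommand{\cro}{\vartriangleleft}

\title{On Shirshov Height and the Size of Lempel-Ziv Factorizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Shirshov's height theorem, an algebra with $l$ generators and a polynomial
identity of degree $n$ is spanned by products of boundedly many powers of short
words. The published bounds on the number of powers are $\Omega(ln^2)$ and
$ln^{O(\log n)}$. We show that $(ln^2)^{1+o(1)}$ powers of words of length
$n(ln)^{o(1)}$ suffice. Both quantities are optimal up to the $o(1)$ terms. For
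words shorter than $n$ we obtain $(ln^3)^{1+o(1)}$ in general and $O(ln^2\log n)$
for semiprime algebras. An explicit family of binary words shows that the
classical method of $n$-divisibility cannot give an exponent below $5/2$.
\end{abstract}

\section{Introduction}

Given an algebra $\cA$ with generators $a_1,\ldots,a_l$, its \emph{$M$-height} is
the least $H$ such that $\cA$ is spanned by the products
$v_1^{e_1}\cdots v_h^{e_h}$, where $h\le H$ and each $v_i$ is a word of length at
most $M$ in the generators. Shirshov~\cite{Shi57} proved that a polynomial
identity of degree $n$ makes the height finite, and one may take $M=n-1$. This
theorem is a basic tool in the theory of polynomial identities. It solves the
Kurosh problem for these algebras and shows that their growth is polynomial
(see~\cite{BBL97,KR05}).

The bound on the height has been lowered several times. Shirshov's own bound was
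only primitive recursive. Kolotov made it doubly exponential (see~\cite{BK12}),
Belov~\cite{Bel92} exponential, and Belov and Kharitonov~\cite{BK12,Kha14}
reached $ln^{O(\log n)}$. These results come from estimating the height of the
words that are not \emph{$n$-divisible}, that is, do not contain $n$ consecutive
blocks in decreasing lexicographic order. In the other direction, generic
matrices need $M\ge\lfloor n/2\rfloor$, and their $M$-height exceeds
$(l-1)\lfloor n/2\rfloor^2$ for every $M$. The problem of closing the gap is
discussed in~\cite{BK12,Kha11}. Two related quantities are better understood.
Belov~\cite{Bel04} determined the Gelfand--Kirillov dimension of relatively free
algebras, which counts only the powers whose exponents are unbounded.
Domokos~\cite{Dom18} bounded the nilpotency index for the identity $\xi^n=0$ by a
polynomial.

In this paper we ask: \emph{is the quadratic lower bound of the right order?} We
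show that it is, up to subpolynomial factors in both parameters: the height is
$(ln^2)^{1+o(1)}$ for some $M=n(ln)^{o(1)}$. If $M$ must be exactly $n-1$, we get
$O(ln^2\log n)$ for semiprime algebras, which is optimal up to the logarithm. For
arbitrary algebras and $M=n-1$ we get $(ln^3)^{1+o(1)}$, so in that case the
exponent is only shown to lie between $2$ and $3$. For words that are not
$n$-divisible the answer is negative: their height is
$\Omega((n/\log n)^{5/2})$ already over two letters.

One step of our proof parallels an idea of K\"arkk\"ainen, Kempa, Nakashima, Puglisi and
Shur~\cite{KKNPS17}. They bound the number of runs in a lexicographically defined
factorization by the size of the Lempel-Ziv (LZ) factorization, using
non-overlapping leftmost occurrences as the link. We also bound the number of runs
by an LZ size, and we also work with non-overlapping leftmost occurrences. In our
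setting, however, the two factorizations belong to two different spanning sets of
words, and a dimension count passes from one to the other.

\section{Basic Notions}

Words are taken over linearly ordered alphabets. We write $u\prec v$ if $u$ and
$v$ have a mismatch and $u$ has the smaller letter at the first one. Thus a word
is incomparable with its prefixes, and $\prec$ is linear on words of equal length.
The \emph{cut} $c$ of $w$, $0\le c\le|w|$, separates $w[1..c]$ from
$w[c+1..|w|]$. A \emph{substring} is a particular occurrence of a \emph{factor}.
Every primitive word has exactly one rotation that is a \emph{Lyndon word}. By the
Fine--Wilf theorem, a word of length at least $p+q$ with periods $p$ and $q$ has
period $\gcd(p,q)$; see~\cite{Lot97}. Logarithms are binary.

We use two greedy left-to-right factorizations. In the \emph{LZ
factorization}~\cite{LZ76}, each \emph{phrase} is the shortest prefix of the
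remaining word that has no occurrence starting further to the left. If there is no
such prefix, the remainder is the last phrase. In the factorization into
\emph{$M$-runs}, each run is the longest prefix of the remaining word with a
period at most $M$. A run is a product of at most two powers of words of length at
most $M$. Every run except the last has length at least $M$, and together with the
next letter it has no period at most $M$.

Algebras are associative, over an arbitrary field. An algebra with an identity of
degree $n$ satisfies a multilinear identity
\begin{equation}\label{eq:identity}
\xi_1\cdots\xi_n=\sum_{\tau\ne\mathrm{id}}\alpha_\tau\,\xi_{\tau(1)}\cdots\xi_{\tau(n)}.
\end{equation}
Let $\cI$ be an ideal of the free algebra on $a_1,\ldots,a_l,\xi_1,\xi_2,\ldots$
that is closed under substitutions. Unless stated otherwise, $\cI$ consists of the
consequences of~\eqref{eq:identity}. A word in $a_1,\ldots,a_l$ is \emph{standard}
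if it is not congruent modulo $\cI$ to a linear combination of smaller words of
the same length. The standard words span every $l$-generated algebra that
satisfies the identities in $\cI$.

\section{Proof of the Upper Bound}

This section is devoted to our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $l,n\ge2$ and
$\gamma=2^{C\sqrt{\log(ln)\log\log(ln)}}$. Let $\cA$ be an algebra with $l$
generators and a polynomial identity of degree $n$. Then:
\begin{enumerate}
\item the $n\gamma$-height of $\cA$ is at most $ln^2\gamma$;
\item the $(n-1)$-height of $\cA$ is at most $ln^3\gamma$;
\item if $\cA$ is semiprime, its $(n-1)$-height is at most $Cln^2\log n$.
\end{enumerate}
\end{theorem}

The plan is as follows. A standard word with many runs forces a certain space to
have large dimension (Section~\ref{sec:runs}). That space is also spanned by the
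words that avoid a two-sided pattern, which we call a crossing
(Section~\ref{sec:crossings}). Many disjoint leftmost occurrences force a large
crossing (Sections~\ref{sec:regions}--\ref{sec:shorter}). So the words of the
second spanning set have short LZ factorizations, there are few of them, and the
dimension is small.

\subsection{Runs and Dimensions}\label{sec:runs}

Consider the words of one fixed length over $a_1,\ldots,a_l,\xi_1,\ldots,\xi_h$
that contain each $\xi_j$ exactly once. Let $\Delta(h,N)$ be the largest dimension
of their span modulo $\cI$, over all lengths up to $N$. The next lemma derives a
new identity by counting dimensions, in the tradition of Regev's codimension
method and of sparse identities (see~\cite{KR05}).

\begin{lemma}\label{lm:runs}
Let $M\ge2$ and $N=4hM^3$. If $M^{2h}>N\Delta(h,N)$, then every standard word has
fewer than $5h$ $M$-runs.
\end{lemma}
\begin{proof}
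Suppose that a standard word $w$ begins with $h$ groups of five runs. In each
group $F_1\cdots F_5$ we choose sets of cuts $S,T$ such that $|S||T|=M^2$,
$\max S<\min T$, $\max T-\min S\le3M^3$, and:
\begin{itemize}
\item any two suffixes of $w$ that start in $S$ have a mismatch, and both
mismatching letters precede $\min T$;
\item any two suffixes that start in $T$ have a mismatch inside the group.
\end{itemize}
If $|F_2|,|F_3|<M^3$, let $S$ consist of the cuts preceding the last $M$ letters
of $F_1$, and $T$ of the cuts following the last $M$ letters of $F_3$. The
mismatches exist because neither $F_2$ nor $F_4$, extended by one letter, has a
period at most $M$. Otherwise one of $F_2,F_3$ has length at least $M^3$. If it
starts at the cut $s$ and has period $\pi\le M$, take $S=\{s\}$ and
$T=\{s+\pi,\ldots,s+M^2\pi\}$. The letter after this run provides the mismatches.

Each of the $M^{2h}$ choices of $(s_j,t_j)\in S_j\times T_j$, $j=1,\ldots,h$,
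gives a word
\[
w[s_1+1..t_1]\,\xi_1\cdots w[s_h+1..t_h]\,\xi_h
\]
of length at most $N$. More than $\Delta(h,N)$ choices give the same length, so a
non-trivial combination of the corresponding words lies in $\cI$. Among the
choices with non-zero coefficient, keep those with the largest suffix of $w$ at
$s_1$, then those with the smallest suffix at $t_1$, then those with the largest
suffix at $s_2$, and so on. A single choice $(s_j,t_j)_j$ remains. Substitute
$w[t_j+1..s_{j+1}]$ for $\xi_j$, where $s_{h+1}=|w|$, and multiply by $w[1..s_1]$
on the left. The remaining choice turns into $w$.

Let another choice with non-zero coefficient first differ from it in the pair
$(s'_j,t'_j)$. It turns into a word of length $|w|$ that begins with
\[
w[1..s_j]\cdot w[s'_j+1..t'_j]\cdot w[t_j+1..s_{j+1}].
\]
If $s'_j\ne s_j$, this word is smaller than $w$ by a mismatch in the second factor.
If $s'_j=s_j$, it is smaller by a mismatch in the third factor, since the suffix
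at $t_j$ is smaller than the suffix at $t'_j$. Thus $w$ is not standard.
\end{proof}

\subsection{Crossings}\label{sec:crossings}

\begin{definition}
Consider an indexed family of words, called \emph{windows}. A \emph{point} $P$ is
a window together with a cut. Its \emph{future} $y(P)$ is the part of the window
after the cut. Its \emph{past} $x(P)$ is the part before the cut, read from right
to left. We write
\[
P\cro Q\quad\text{if}\quad x(P)\prec x(Q)\ \text{ and }\ y(P)\succ y(Q).
\]
A \emph{crossing} is a set of points linearly ordered by $\cro$.
\end{definition}

Let $P+d$ be the point obtained by moving the cut $d$ letters to the right. Such a
shift preserves a crossing if all its cuts pass over the same letters. In
particular, call a crossing a \emph{bundle} for a word $u$ if its points lie at
the same cut of $u$, each in some occurrence of $u$. A bundle can be shifted to
any other cut of $u$.

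A word over $\{1,\ldots,\sigma\}$ is \emph{settled} if it has no $n+1$ disjoint
substrings that, taken as windows, carry a crossing with one point in each. The
following exchange argument is modelled on the crossing lemma of Aubry--Mather
theory~\cite{Ban88}.

\begin{lemma}\label{lm:settled}
Color the letters by $1,\ldots,\sigma$ in any way. Modulo $\cI$, every word is a
combination of those of its rearrangements whose words of colors are settled.
\end{lemma}
\begin{proof}
Order $\mathbb{Z}[\varepsilon]$ by the sign of the lowest non-zero coefficient.
For a word of colors $w$, viewed as a column vector, put
\[
E(w)=\sum_{p\le q}w[p]w[q]\varepsilon^{q-p}=w^{\mathsf T}(1-\varepsilon S)^{-1}w,
\]
where $S$ is the matrix of the successor relation on positions. Suppose that $w$
is not settled. The $n+1$ cuts of a crossing delimit $n$ consecutive blocks. We
show that every non-trivial permutation of these blocks increases $E$. The lemma
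then follows from~\eqref{eq:identity}, since there are finitely many
rearrangements.

Number the cuts in the order $\cro$. In the permuted word $w'$, the position that
preceded cut $i$ is followed by the position that followed cut $\tau(i)$, for some
$\tau\ne\mathrm{id}$. Let $S'$ be the new successor matrix on the same positions.
Then
\[
E(w')-E(w)=\varepsilon\,w^{\mathsf T}(1-\varepsilon S)^{-1}(S'-S)(1-\varepsilon S')^{-1}w
=\varepsilon\sum_i X_i\,(Y_{\tau(i)}-Y_i).
\]
Here the coefficients of $X_i$ are the letters of $w$ read leftwards from cut $i$.
Those of $Y_i$ are the letters of $w'$ read rightwards from the position that
followed cut $i$. Since the windows are disjoint, $Y_i$ begins with the whole
future of the $i$th point. Hence $X_1<\cdots<X_{n+1}$ and $Y_1>\cdots>Y_{n+1}$,
and the sum is positive by the rearrangement inequality.
\end{proof}

The exponent $2$ in Theorem~\ref{thm:main} comes from the next lemma.

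\begin{lemma}\label{lm:aligned}
Take $H$ distinct words of length $L\ge1$ over $\sigma$ letters, and let $p\ge1$.
If at each cut $c=0,\ldots,L$ no $p+1$ of these words form a crossing, then
$H\le2\sigma p^2L$.
\end{lemma}
\begin{proof}
We recall some facts on Young tableaux~\cite[Ch.~2, 3, 5]{Ful97}. The number of
rows in the insertion tableau of a word is the length of its longest strictly
decreasing subsequence. Concatenation of words corresponds to the product of
tableaux. Restricting a word to an interval of the alphabet corresponds to
restricting its tableau and rectifying. Finally, each of the following two numbers
equals the number of Littlewood--Richardson tableaux of shape $\nu/\alpha$ and
content $\beta$:
\begin{itemize}
\item the number of factorizations of a given tableau of shape $\nu$ into tableaux
of shapes $\alpha,\beta$;
\item the number of skew tableaux of shape $\nu/\alpha$ with a given rectification
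of shape $\beta$.
\end{itemize}
If $\nu$ has at most $p$ rows and $m$ cells, a Littlewood--Richardson tableau is
determined by either one of $\nu,\alpha$ together with the multiplicities of
$1,\ldots,p$ in each row. There are at most $(m+1)^{p^2}$ such lists of
multiplicities.

Take a multiset of $m$ of the given words. For a cut $c$, sort it by futures,
breaking ties by pasts, and let $V_c$ be the resulting sequence of pasts. Regard
the pasts as letters, and let $T_c$ be the insertion tableau of $V_c$. A strictly
decreasing subsequence of $V_c$ gives a crossing, so $T_c$ has at most $p$ rows.

Write $V_c=V^1\cdots V^\sigma$ according to the first letter of the future. Given
$T_c$, there are at most $(m+1)^{(\sigma-1)p^2}$ possibilities for the tableaux of
$V^1,\ldots,V^\sigma$. At the cut $c+1$, the pasts that begin with a letter $a$
form an interval. The restriction of $V_{c+1}$ to this interval is $V^a$ with $a$
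prepended to each entry. Adding these intervals one at a time, we see that the
tableaux of the $V^a$ leave at most $(m+1)^{(\sigma-1)p^2}$ possibilities for
$T_{c+1}$.

The tableau $T_0$ depends only on $m$, and $T_L$ determines the multiset.
Therefore $\binom{m+H-1}{H-1}\le(m+1)^{2(\sigma-1)p^2L}$. Letting $m\to\infty$
gives $H-1\le2(\sigma-1)p^2L$.
\end{proof}

We want to apply Lemma~\ref{lm:aligned} to the factors of a settled word. The
obstacle is that the resulting crossing may have many points in one window,
whereas Lemma~\ref{lm:settled} needs them in different windows. We now state the
lemma that removes this obstacle.

Fix $N$ larger than a suitable absolute constant, and put
\[
\lambda=\lceil\log N\rceil,\qquad
\rho=2^{\lceil\sqrt{\lambda\log\lambda}\rceil},\qquad K=\rho^3 .
\]
Then $\lambda^{\lambda/\log\rho}\le\rho$, and we may assume that $\rho$ exceeds any
fixed power of $\lambda$. The notation $X\gtrsim Y$ means $X\ge Y/\lambda^{O(1)}$,
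with an absolute constant in the exponent.

\begin{definition}
An \emph{$L$-family} $\cU$ is a non-empty family of windows of length $4L$ over
$\sigma$ letters, of total length at most $N$. The \emph{core} of a window
consists of its middle $2L$ letters. The family is \emph{diverse} if, for every
$k$, the cores of any $k$ windows contain at least $kL/\rho$ distinct factors of
length $L$. The \emph{width} $W(\cU)$ is the largest size of a crossing with at
most $2K$ points in each window.
\end{definition}

\begin{lemma}\label{lm:key}
Every diverse $L$-family satisfies $|\cU|\le\rho^{O(1)}\sigma\,W(\cU)^2$.
\end{lemma}

The proof occupies the next three subsections. We keep a stock of crossings and
use it to spread a given crossing over many windows. If the stock occupies too
many windows, it yields a diverse family of shorter windows, and we start again.
Until the proof of Lemma~\ref{lm:key}, we fix an $L$-family $\cU$ with
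$L\ge\rho^2$.

\subsection{Anchors and Regions}\label{sec:regions}

The \emph{margin} of a point is the distance from its cut to the nearer end of its
window. The \emph{scales} are $1$ and the powers of two in $[\rho,L/\rho]$.

Fix a scale $R\ge\rho$. A word is \emph{periodic} if it has a period at most
$R/1000$, and a \emph{root} is a Lyndon word of length at most $R/1000$. Given a
root $v$ and a point, let $i$ and $j$ be the numbers of consecutive copies of $v$
immediately before and after the cut. We call $(i,j)$ the \emph{cell} of the
point, $e=i+j$ its \emph{exponent}, and the substring $v^e$ its \emph{stretch}.
Since $v$ is primitive, distinct stretches of $v$ overlap in fewer than $|v|$
letters.

The future of the point is \emph{low}, \emph{high} or \emph{endless} if it is,
respectively, smaller than, larger than, or a prefix of $vvv\cdots$. The past is
labelled in the same way, using the reversal of $v$. The two labels form the
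\emph{type} of the point. Low futures increase with $j$ and high futures decrease
with $j$, and the same holds for pasts and $i$.

Given a set $Z$ of words of length $R/2$, call a point of margin at least $R$ an
\emph{anchor} if
\begin{itemize}
\item its future begins with a word of $Z$, or
\item for some root $v$, one of $i,j$ is zero and the other is at least
$R/(4|v|)$.
\end{itemize}
This depends only on the $R$ letters on each side of the cut. Anchors are a
variant of the synchronizing sets of Kempa and Kociumaka~\cite{KK19}.

\begin{lemma}\label{lm:anchors}
The set $Z$ can be chosen so that:
\begin{enumerate}
\item any $R$ consecutive cuts of a window include $O(\lambda)$ anchors;
\item every non-periodic factor $u$ of length $R$ has a cut that is an anchor in
all occurrences of $u$ in which it has margin at least $R$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put each non-periodic word of length $R/2$ into $Z$ independently with probability
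$4000\lambda/R$. Occurrences of such a word are more than $R/1000$ apart. By the
Chernoff bound and a union bound, with probability greater than $1/2$ at most
$8000\lambda$ distinct words of $Z$ start at any $R$ consecutive cuts. Each of
them starts there at most $1000$ times. Next, two anchors of the second kind with
$j=0$ are at least $R/8$ apart. Otherwise their stretches would overlap in more
than $R/8$ letters, so by the Fine--Wilf theorem they would have the same root and
coincide. The case $i=0$ is symmetric, and (1) follows.

If all factors of $u$ of length $R/2$ are non-periodic, then more than $R/1000$ of
them are distinct, and $Z$ misses them with probability at most $e^{-4\lambda}$. A
union bound handles all such $u$. Otherwise, extend a periodic factor of length
$R/2$ maximally inside $u$, keeping its least period. The period breaks inside
$u$, say on the right. The cut after the last full copy of the corresponding root
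is then an anchor of the second kind.
\end{proof}

We fix such a set $Z$ for each scale $R\ge\rho$. At scale $1$ every point is an
anchor. In the definitions below, sets of points contain only points of margin at
least $L/2$.

Let $x_r$ and $y_r$ denote the prefixes of length $r$ of the past and the future.
For a set $G$ of points, $\bx_r(G)$ is the set of points whose $x_r$ and $y_r$ both
lie between their extreme values on $G$. A common prefix of length at most $r$ of
the pasts (or futures) in $G$ is shared by the whole box.

For each scale $R$, list the values of $x_{3R}$ in increasing order, and likewise
those of $y_{3R}$. Halving a list recursively produces its \emph{dyadic
intervals}, including the whole list. Each entry lies in $O(\lambda)$ of them, and
each interval is a union of $O(\lambda)$ of them.

\begin{definition}
There are two kinds of \emph{regions} of scale $R$.
\begin{itemize}
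\item A \emph{box region} is the set of points whose $x_{3R}$ and $y_{3R}$ lie in
two given dyadic intervals, provided that all these points are anchors.
\item For $R\ge\rho$, a \emph{run region} is given by a root $v$, a type, a power
of two $b\le2N$, and a number $t\in\{t_0,2t_0,\ldots,60t_0\}$, where
$t_0=\lceil R/(50|v|)\rceil\ge20$. It is the set of points of this type with
$i\ge t$ and $j<b$. Its mirror image, with $j\ge t$ and $i<b$, is also a run
region.
\end{itemize}
\end{definition}

Our arguments are symmetric in the past and the future, so we treat only one of
two mirror cases. The next lemma splits a large part of any crossing into pieces
that can be replaced independently of each other.

\begin{lemma}\label{lm:split}
Let $R\ge\rho$ be a scale, $r=R/64$, and let $A$ be a crossing with margins at
least $3L/4$. There are disjoint intervals $G_1,\ldots,G_k$ of $A$, non-empty sets
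$C_a\subseteq G_a$ with $\sum|C_a|\gtrsim|A|$, integers $|d_a|\le2R$, and regions
$D_a$ of scale $R$ such that the sets $E_a=\{P: P+d_a\in D_a\}$ satisfy:
\begin{enumerate}
\item $C_a\subseteq E_a\subseteq\bx_r(G_a)$, and $x_r$ or $y_r$ is constant on
$G_a$;
\item $P\cro Q$ whenever $P\in E_a$, $Q\in E_{a'}$ and $a<a'$;
\item the letters between $P$ and $P+d_a$ are the same for all $P\in E_a$.
\end{enumerate}
\end{lemma}
\begin{proof}
Both $x_R$ and $y_R$ are monotone along $A$. Cut $A$ greedily into longest
intervals on which one of them is constant. By maximality, non-adjacent intervals
share no value of $x_R$ and no value of $y_R$. Keep either the odd or the even
intervals, and apply the pigeonhole principle twice more. Up to symmetry, we get
intervals $G_1,\ldots,G_k$ with at least $|A|/8$ points in total, such that $x_R$
is constant on each of them and these $k$ words are all periodic or all
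non-periodic.

In the non-periodic case put $H_a=\bx_R(G_a)$. In the periodic case let $H_a$
consist of the points that have the same $x_r$ as $G_a$ and whose $y_R$ lies
between its extreme values on $G_a$. By the Fine--Wilf theorem, distinct periodic
words of length $R$ differ within their first $R/500$ letters. So in both cases
the sets $H_a$ have property (2), and $H_a\subseteq\bx_r(G_a)$. It remains to find,
for each $G=G_a$, suitable $C,d,D$ with $|C|\gtrsim|G|$ and $E\subseteq H$.

We first make an observation. Suppose that $C\subseteq G$ is a bundle for a word
$u$, $|u|\le3R$, that begins with the $R$ letters before the cut. Suppose that the
shift $d$ leads to a cut of $u$, and that $\bx_{3R}(C+d)$ consists of anchors. All
points of this box lie at the same cut of $u$, and shifting them back by $d$ leads
into $\bx_R(C)\subseteq H$. The box is a union of $O(\lambda^2)$ box regions. We
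can take for $D$ the one that contains the most points of $C+d$, and shrink $C$
accordingly. By Lemma~\ref{lm:anchors}, this settles the non-periodic case.

In the periodic case, let $v$ be the root corresponding to the least period $\pi$
of the $R$ letters before the cut. Shift $G$ by the $d_0\in(-\pi,0]$ that puts the
cut after a copy of $v$; then $i\ge R/\pi-2$. Keep at least a ninth of the points,
all of one type, and let $j_-$ and $j_+$ be their extreme values of $j$. Put
$J=\lceil R/\pi\rceil+1$, and keep the largest of the four classes
\[
j=j_-<J,\qquad j=j_+<J,\qquad j_-<j<\min(j_+,J),\qquad j\ge J .
\]
Because of the margins, a future with $j<J$ is not endless. In the first two
classes, take $d=d_0+j\pi$. The shifted futures all have $j=0$, and they are all
low or all high. Hence $j=0$ throughout their box $\bx_{3R}$, which therefore
consists of anchors, and the observation applies.

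In the third class, cover the stated range of $j$ by two subintervals whose length
$b$ is a power of two. Keep the points in the more populated one, $[j_1,j_1+b)$.
In the fourth class take $j_1=J$ and a power of two $b\in[N,2N]$. In both cases
$1\le j_1\le J$. Put $d=d_0+j_1\pi$, and let $t$ be the least multiple of $t_0$
with $t\ge j_1+t_0$. Then $t\le60t_0$ and $t\le j_1+R/\pi-2$. So the shift by $d$
takes the kept points of $G$ into the run region $D$ with these parameters.

Conversely, let $P+d\in D$. Then $P+d_0$ has the chosen type, $i\ge t_0$, and
$j\in[j_1,j_1+b)$. This gives (3) and the required value of $x_r(P)$. In the third
class, $y(P)$ lies between the futures of the points of $G$ that gave $j_-$ and
$j_+$. In the fourth class, $y_R(P)$ is the same periodic word as for the kept
points. Thus $P\in H$.
\end{proof}

\subsection{Stocks}\label{sec:stocks}

Give every region $K$ \emph{ordinary bins}. In addition, give every run region of
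type (low, low) or (high, high) a set of $\min(b,B)$ \emph{spare bins} for each
power of two $B\le N$.

\begin{definition}
A \emph{stock} puts a crossing, possibly empty, into every bin so that:
\begin{itemize}
\item a bin of a region $D$ of scale $R$ holds only points of $D$ with margin at
least $L/2+10R$;
\item the points in a spare bin have a common cell with $e\ge t+B-1$, and the
margin bound holds at every cut of their stretches;
\item each window contains at most $2K$ stored points, counted with multiplicity.
\end{itemize}
\end{definition}

Rank the bins by increasing scale, with ordinary bins before spare bins at each
scale. Fix a stock that lexicographically maximizes the sequence of the total
numbers of points in the successive ranks. A window is \emph{light} if it contains
at most $K$ stored points.

Maximality gives the following \emph{exchange property}. Suppose that a crossing
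meets the conditions for some bin. Suppose also that it is obtained by shifting
distinct stored points of later ranks, or that it lies in light windows and has at
most $K$ points in each. Then the bin already holds at least as many points as
this crossing. Otherwise we could put the crossing into the bin and empty the bins
it came from.

\begin{lemma}\label{lm:twist}
The contents of the spare bins with given $D$ and $B$ can be shifted so that
together they form one crossing that meets the conditions for an ordinary bin
of $D$.
\end{lemma}
\begin{proof}
Number the non-empty bins $k=0,1,\ldots$ in order of non-increasing exponent $e$.
The $k$th bin holds a bundle for $v^e$. Shift it to the cell $(e-k,k)$. This cell
lies in $D$ because $k<\min(b,B)$. As $k$ grows, $j$ strictly increases and $i$
strictly decreases. Since the past and the future have the same label, the union
is a crossing.
\end{proof}

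A crossing is \emph{$m$-deep} if its cuts and all mismatches between its points
remain after $m$ letters are deleted from both ends of every window.

\begin{lemma}\label{lm:stock}
For a suitable absolute constant $c$, put $\theta(R)=\lambda^{-c\log_\rho(L/R)}$.
Let $D$ be a region of scale $R$, and let $A\subseteq D$ be an $(L-10R)$-deep
crossing in light windows. Then every ordinary bin of $D$ holds at least
$\theta(R)|A|$ points.
\end{lemma}
\begin{proof}
We use downward induction on $R$. Note that $\theta(R)\le\lambda^{-c}$, and that
$\theta(R')\ge\lambda^c\theta(R)$ for $R'\ge\rho R$. The exponents hidden in
$\gtrsim$ will not depend on $c$. If $|A|\le4$, the exchange property applies to
$A$ itself, so let $|A|>4$.

\emph{Step 1: choosing a subset $A'\subseteq A$ and a power of two $g\ge R$.} If
$D$ is a box region, put $A'=A$ and $g=R$.

Let $D$ be a run region. Neither of its labels is endless, since two endless
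words have no mismatch. Discard one point with the largest $i$ and one with the
largest $j$. Each remaining point has mismatches with these points beyond both
ends of its stretch, so all cuts of its stretch have margin at least $L-10R$. By
the pigeonhole principle, keep $\gtrsim|A|$ points with $B\le e-t+1<2B$, where $B$
is a power of two. Let $g$ be the least power of two that is at least
$\max(R,(t+2B)|v|)$. The kept points satisfy
\begin{equation}\label{eq:stretch}
g/50\le e|v|\quad\text{and}\quad(e+1)|v|\le g .
\end{equation}
We choose $A'$ among them so that
\begin{equation}\label{eq:monotone}
\text{$e$ is monotone along $A'$, and points of $A'$ with equal $e$ have equal cells.}
\end{equation}
If the two labels differ, then $i$ and $j$ are monotone in the same direction, and
we take all kept points.

If the labels agree, traverse the occupied cells so that $i$ is non-decreasing and
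$j$ is non-increasing. Here $0\le j<b'=\min(b,2B)$. Call a cell a \emph{record} if
its exponent exceeds all earlier ones. At most $b'$ steps decrease $j$. Consider
the gap between the largest exponent so far and the current one. It grows only in
those steps, by at most $b'$ in total, and it shrinks in every other step that
leads to a non-record. So there are at most $2b'$ non-records. If the records
contain at least half of the kept points, let $A'$ consist of these points.
Otherwise let $A'$ consist of the points in the most populated cell. We call this
last case \emph{exceptional}; in it, $\min(b,B)\,|A'|\gtrsim|A|$. In all other
cases $|A'|\gtrsim|A|$.

\emph{Step 2: replacing $A'$.} We construct a crossing $A''$ with
\begin{equation}\label{eq:replacement}
|A''|\gtrsim\lambda^c\theta(R)|A'|
\end{equation}
to which the exchange property applies. The bins in question are the ordinary bins
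of $D$ or, in the exceptional case, the spare bins of $D$ with parameter $B$. Put
$R'=\rho g$.

If $R'>L/\rho$, take $A''=A'$. For a box region, a window has
$O(\lambda L/R)=O(\lambda\rho^2)$ anchors. For a run region, distinct points of
$A'$ have distinct stretches by~\eqref{eq:monotone}, and by~\eqref{eq:stretch} a
window has $O(L/g)=O(\rho^2)$ such stretches. In both cases $A'$ has at most $K$
points in each window, and its margins are large enough.

Otherwise $R'$ is a scale. Apply Lemma~\ref{lm:split} to $A'$ at scale $R'$, with
$r=R'/64\ge3g$. We have $\bx_r(G_a)\subseteq D$. For a box region this is
immediate. For a run region, \eqref{eq:stretch} shows that the points of
$\bx_r(G_a)$ have the type of $D$, and that their values of $i$ and $j$ lie
between the extreme values on $G_a$.

We claim that no region occurs more than $K$ times among $D_1,\ldots,D_k$. Fix one
of these regions, and a point $Q$ of it that belongs to one of the sets $C_a+d_a$.
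For every index $a$ at which this region occurs, we have $Q-d_a\in E_a\subseteq D$.
These points are distinct and lie within $2R'$ letters of $Q$. If $D$ is a box
region, they are anchors of scale $R$, so there are $O(\lambda\rho)$ of them.

Now let $D$ be a run region. On $\bx_r(G_a)$ one of $i,j$ is constant, so there
the exponent determines the cell. It ranges between the extreme exponents of
$G_a$. By~\eqref{eq:monotone}, the ranges for two indices can share only a common
endpoint, and that endpoint belongs to the same cell in both. So if two of the
points $Q-d_a$ had the same stretch, they would have the same cell and coincide.
Thus their stretches are distinct, and there are $O(R'/g)=O(\rho)$ of them. The
claim follows.

We can therefore assign to each $a$ its own ordinary bin of $D_a$. The set
$C_a+d_a$ is an $(L-10R')$-deep crossing in light windows, so by induction this
bin holds at least $\theta(R')|C_a|$ points. Shift its contents by $-d_a$, and let
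$A''$ be the union over all $a$. By Lemma~\ref{lm:split}, $A''$ is a crossing in
$D$ and satisfies~\eqref{eq:replacement}. Every cut within $g$ letters of one of
its points has margin at least $L/2+8R'-g\ge L/2+10R$. In the exceptional case,
all points of $A''$ have the same cell as $A'$. So $A''$ is as required.

\emph{Step 3: conclusion.} Outside the exceptional case, every ordinary bin of $D$
holds at least $|A''|$ points. In the exceptional case this is true of each of the
$\min(b,B)$ spare bins. Then, by Lemma~\ref{lm:twist} and a second exchange, every
ordinary bin holds at least $\min(b,B)\,|A''|$ points. In both cases the number is
$\gtrsim\lambda^c\theta(R)|A|$, which is at least $\theta(R)|A|$ if $c$ is large
enough.
\end{proof}

\subsection{Shorter Windows}\label{sec:shorter}

Lemma~\ref{lm:stock} is useful when many windows are light. We now treat the
opposite case.

\begin{lemma}\label{lm:shorter}
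If fewer than half of the windows are light, then there is a diverse $L'$-family
$\cU'$ with $L'\le L/\sqrt\rho$ and $|\cU'|/W(\cU')^2\gtrsim|\cU|/W(\cU)^2$.
\end{lemma}
\begin{proof}
The stock has more than $K|\cU|/2$ points. We restrict attention to the regions of
one scale $R$ and one kind, chosen so that they store $\gtrsim K|\cU|$ points. Put
$\kappa=K\lambda^4$. We shall find integers $s,L'$ and select $\gtrsim K|\cU|$ of
these points. Each selected point gets a \emph{key}, and a \emph{word} of length
$4L'$ that occurs in its window, so that:
\begin{enumerate}
\item[(a)] at most $32\kappa s^2$ selected points have the same key;
\item[(b)] if $s\ge2$, then for each selected point there are at least $2\kappa s$
stored points that can be shifted to form at most $\kappa$ bundles for its word,
and these sets of stored points are disjoint for different keys;
\item[(c)] the cores of any $k$ words with different keys contain at least
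$kL'/\rho$ distinct factors of length $L'$.
\end{enumerate}

\emph{Box regions.} Put $r_a=3R\cdot8^a$. For a stored point, let $\mu_a$ be the
number of stored points with the same pair $(x_{r_a},y_{r_a})$, and put
$s_a=\lceil\mu_a/(4\kappa)\rceil\le N$. There is an $a\le\lceil\log\lambda\rceil$
with $s_a\le2s_{a+1}^2$. Indeed, $\log s_a$ is at least halved at every step where
this inequality fails, and it cannot fail when $s_a\le2$. By the pigeonhole
principle, select points with a common value of $a$ and with $s\le s_{a+1}<2s$,
where $s$ is a power of two.

The key of a point is $(x_{r_a},y_{r_a})$. Its word consists of the $r_{a+1}$
letters on each side of the cut, so $L'=4r_a=O(\lambda^3R)$. Then (a) holds because
$\mu_a\le8\kappa s_{a+1}^2$. For (b), we have $\mu_{a+1}>4\kappa(s-1)\ge2\kappa s$,
and the points counted by $\mu_{a+1}$ lie in $O(K\lambda^2)$ bins. For (c), each
core has more than $L'/2$ substrings of length $L'$ that cover its central $2r_a$
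letters. Fix one occurrence of such a factor in a window of $\cU$. Each way in
which the factor arises, from some key at some offset, marks a different anchor
in this occurrence. So the factor arises at most
$O(\lambda L'/R)=O(\lambda^4)\le\rho/2$ times, and (c) follows.

\emph{Run regions.} The key of a stored point is the root $v$ of its region. Let
$\mu$ be the number of stored points with this key. Select points with
$s\le\lceil\mu/(4\kappa)\rceil<2s$ and $\pi\le|v|<2\pi$, for common powers of two
$s$ and $\pi$. The word is the prefix of $v^{16}$ of length $16\pi$, so $L'=4\pi$.
Property (a) is clear. There are $O(\lambda)$ regions with root $v$. By
Lemma~\ref{lm:twist}, the points stored for each of them can be shifted to form
$K+O(\lambda)$ crossings inside it. These are bundles for $v^{20}$, since
$t\ge20$, and (b) follows. Each core has $|v|\ge L'/4$ distinct factors of length
$L'$, and by the Fine--Wilf theorem different roots share none. This gives (c).

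In both cases $L'=O(\lambda^3L/\rho)\le L/\sqrt\rho$. Now greedily pick selected
points with pairwise different keys and pairwise different windows. By (a), each
pick excludes at most $32\kappa s^2+2K$ points. Let $\cU'$ be the family of the
words of the picked points. It is a diverse $L'$-family by (c), and
$|\cU|\ge|\cU'|\gtrsim|\cU|/s^2$.

To each word of $\cU'$ we attach $2K$ bundles of size $s$ for that word. If $s=1$,
take $2K$ copies of a point in an occurrence of the word in the window of the
picked point. If $s\ge2$, chop the bundles from (b) into pieces of size $s$. Fewer
than $\kappa s$ points are left over, so there are at least $\kappa\ge2K$ pieces.
In both cases the attached bundles together have at most $2K$ points in each
window of $\cU$.

Take a crossing that attains $W(\cU')$. Replace each of its points by a separate
bundle attached to its word, shifted to the cut of that point. Points of different
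bundles are compared by mismatches inside the words of $\cU'$, so the result is a
crossing. Thus $W(\cU)\ge sW(\cU')$, which completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lm:key}]
Apply Lemma~\ref{lm:shorter} repeatedly, for as long as $L\ge\rho^2$ and fewer than
half of the windows are light. There are at most $2\lambda/\log\rho$ rounds, so the
ratio $|\cU|/W(\cU)^2$ drops by a factor of at most
$\lambda^{O(\lambda/\log\rho)}=\rho^{O(1)}$. It remains to bound this ratio for the
final family.

In that family, there is a set of at least half of the windows in which every
$L$-deep crossing has size at most $p=\rho^{O(1)}W(\cU)$. If $L<\rho^2$, this is
because a window has at most $2K$ cuts. Otherwise take the light windows, and
apply Lemma~\ref{lm:stock} to the box region of scale $1$ given by the two whole
lists. A bin holds at most $W(\cU)$ points, and $1/\theta(1)\le\rho^c$.

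The cores of these windows contain at least $|\cU|L/(2\rho)$ distinct factors of
length $L$. A crossing of such factors gives an $L$-deep crossing in the windows.
Hence Lemma~\ref{lm:aligned} yields $|\cU|L/(2\rho)\le2\sigma p^2L$.
\end{proof}

\subsection{Proof of the Main Theorem}

We now apply Lemma~\ref{lm:key} to non-overlapping leftmost occurrences. The
grouping of LZ phrases by length follows Raskhodnikova et al.~\cite{RRRS13}.

\begin{lemma}\label{lm:lz}
Let $\sigma\le N$. A settled word of length at most $N$ over $\sigma$ letters has
at most $\sigma n^2\rho^{O(1)}$ LZ phrases. Consequently, there are at most
$2^{\sigma n^2\rho^{O(1)}}$ such words.
\end{lemma}
\begin{proof}
Ignore the last phrase. For a power of two $L\ge2$, consider the phrases with
length in $(L/4,L/2]$. Drop the first eight and the last eight, and keep every
sixteenth of the others. Around the start of each kept phrase, take the window
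with $2L$ letters on either side. These windows are disjoint substrings of a
settled word, so their family has width at most $2Kn$.

Each core has at least $L/2$ substrings of length $L$ that contain its phrase. The
phrase is a leftmost occurrence, and hence so are all these substrings. They are
therefore pairwise distinct as words, and the family is diverse. By
Lemma~\ref{lm:key} it has at most $\sigma n^2\rho^{O(1)}$ windows. Summing over
the $O(\lambda)$ values of $L$ proves the first claim.

Given the preceding text, a phrase is determined by its length, its last letter,
and an earlier position where the rest of it starts. This takes $O(\lambda)$ bits,
which proves the second claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Shirshov's theorem, we may assume that $ln$ exceeds any given constant, after
increasing $C$ if necessary.

(1) Apply Lemma~\ref{lm:lz} with $N=(ln)^{20}$ and $\sigma=2l$. It bounds the
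number of settled words by $2^{ln^2\Gamma}$, for an integer $\Gamma\ge2$ with
$\Gamma=2^{O(\sqrt{\log(ln)\log\log(ln)})}$. Put
\[
q=(n\Gamma)^2,\qquad h=lq,\qquad M=2n\Gamma,\qquad N'=4hM^3 .
\]
For large $ln$ we have $N'\le N$ and $N'<2^h$. Give each of $a_1,\ldots,a_l$ its
own color, and divide $\xi_1,\ldots,\xi_h$ into $l$ further color classes of size
$q$. A word of colors comes from at most $(q!)^l\le q^h$ words that contain each
$\xi_j$ once. By Lemma~\ref{lm:settled},
\[
N'\Delta(h,N')\le N'\,2^{ln^2\Gamma}q^h<4^hq^h=M^{2h}.
\]
By Lemma~\ref{lm:runs}, standard words have fewer than $5h$ $M$-runs. So the
$M$-height is at most $10h=10\,ln^2\Gamma^2$.

(2) Consider an $M$-run of a standard word, with least period $\pi$. If $\pi<n$,
the run is a product of at most two powers of words shorter than $n$. If
$\pi\ge n$, the run is shorter than $2n\pi$. Otherwise it would contain $v^{2n}$
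for a primitive word $v$ of length $\pi$. We could then pick $n$ distinct
rotations of $v$ in decreasing order, one from each of $n$ consecutive squares
$v^2$. Applying~\eqref{eq:identity} to the blocks that start with these rotations
would express the word by smaller words. So in this case the run splits into at
most $4M$ words shorter than $n$. The $(n-1)$-height is thus at most
$20hM=40\,ln^3\Gamma^3$.

(3) Put $d=\lfloor n/2\rfloor$. By the theorems of Kaplansky and
Posner~\cite{Pro73}, $\cA$ embeds in a product of matrix algebras of order at most
$d$ over extension fields. If $d=1$, then $\cA$ is commutative and has height at
most $l$. If $d\ge2$, let $\cI$ be the ideal of identities of generic $d\times d$
matrices. Evaluate a word from the definition of $\Delta(h,N')$ at generic
matrices. Each of the $d^2$ entries is linear in the entries of each $\xi_j$, and
has degree at most $N'$ in the other $ld^2$ variables. Hence
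\[
\Delta(h,N')\le d^{2h+2}\binom{N'+ld^2}{ld^2}.
\]
Take $M=2d-1\ge3d/2$, $h=\lceil c\,ld^2\log d\rceil$ and $N'=4hM^3$. Then
\[
N'd^2\binom{N'+ld^2}{ld^2}=2^{O(ld^2\log(cd))}<(9/4)^h
\]
for a large enough absolute constant $c$. So Lemma~\ref{lm:runs} applies, and the
$M$-height is at most $10h$. Since $M\le n-1$, the claim follows.
\end{proof}

\section{Lower Bounds}

We first recall why the exponents in parts 1 and 3 of Theorem~\ref{thm:main}
cannot be lowered; see~\cite{BK12}. The algebra of $l$ generic matrices of order
$d=\lfloor n/2\rfloor$ is a domain, satisfies the standard identity of degree
$2d$, and has Gelfand--Kirillov dimension $(l-1)d^2+1$~\cite{Pro73}. In an algebra
of $M$-height $H$, the words of length at most $N$ span a space of dimension
$O(N^H)$. So the $M$-height of generic matrices is at least $(l-1)d^2+1$ for every
$M$. It is infinite for $M<d$~\cite{BBL97}.

A word is \emph{$n$-divisible} if it has a factor $w_1\cdots w_n$ with
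$w_1\succ\cdots\succ w_n$. Standard words are not $n$-divisible, but this property
alone does not imply Theorem~\ref{thm:main}. For $k,m\ge1$ consider the binary
word
\[
s_{k,m}=\prod_{(a,b,c)}(abac)^{2m},
\]
where the triples $(a,b,c)\in\{0,1\}^{2k}\times\{0,1\}^{2k}\times\{0,1\}^{k}$ are
taken in increasing lexicographic order. For example,
$s_{1,1}=(0000000)^2(0000001)^2(0001000)^2\cdots(1111111)^2$.

\begin{theorem}
The word $s_{k,m}$ is not $n$-divisible for $n>7k4^k$. If $m>M$, it is not a
product of fewer than $32^k$ powers of words of length at most $M$. Hence, for
every $M$, some binary word that is not $n$-divisible needs
$\Omega((n/\log n)^{5/2})$ such powers.
\end{theorem}
\begin{proof}
Append infinitely many letters $1$, and cut the result into blocks
$u_1,u_2,\ldots$ of length $7k$. The blocks are non-decreasing, so the infinite
words $u_tu_{t+1}\cdots$ are non-decreasing as well. Write a block as $aba'a''c$,
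where $a=a'a''$ and $|a'|=|a''|=k$. Color each position by its offset in the block
and by $2k$ further bits, namely
\begin{itemize}
\item by $a$, if the position lies in the initial $a$;
\item by $b$, if it lies in $b$;
\item by $(a',c)$, if it lies in $a'$;
\item by $(a'',c)$, if it lies in $a''c$.
\end{itemize}
Fix a color, and consider the part of the block that starts at a position of this
color. In the four cases it is ordered by $(b,c)$, ordered by $(a,c)$, ordered by
$a''$, and constant, respectively. In each case it is non-decreasing from left to
right. Hence the suffixes that start at positions of one color are non-decreasing.
An $n$-division gives $n$ strictly decreasing suffixes, so $n$ is at most the
number of colors, which is $7k4^k$.

At each change of the triple there is a substring $u^m(u')^m$ with $|u|=|u'|$ and
$u\ne u'$. If it had a period $\pi\le M<m$, then by the Fine--Wilf theorem it would
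have the period $\gcd(\pi,|u|)$, which is impossible. So each of these $32^k-1$
non-overlapping substrings contains a boundary between two powers. For the last
statement, take the largest $k$ with $7k4^k<n$.
\end{proof}

\end{document}
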